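# Hopf algebras of dimension $p^3$ and finite tensor categories of dimension $p$ and $p^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over an algebraically closed field of characteristic zero, we prove that every Hopf algebra of dimension $p^3$ is semisimple, pointed, or dual to a pointed Hopf algebra. This completes the classification in dimension $p^3$. We also prove that quasi-Hopf algebras of prime dimension are commutative and cocommutative, and we classify finite tensor categories of dimension $p^2$. The starting point is a Verlinde-type reciprocity for the action of the tensor product on twisted Hochschild homology.

## 1. Introduction

Throughout, $k$ is algebraically closed of characteristic zero and $p$ is a prime. The dimension of an object or a tensor category is its Frobenius–Perron dimension. A tensor category is *pointed* if all its simple objects are invertible.

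### Previous results

Hopf algebras of dimension $p$ were classified by Zhu [Z]. The classification in dimension $p^2$ was completed by Ng [N], and in dimension $pq$ very recently by Zhen, Liu and Yu [ZLY].

In dimension $p^3$, the semisimple Hopf algebras were classified by Masuoka [M] and the pointed ones in [AS, CD, SvO]. García [G] conjectured that these and their duals are the only ones. He proved partial results, including the ribbon case. The full statement was known only for $p=2$ [S] and $p=3$ [BG].

Less was known for finite tensor categories. Etingof [E] records the conjecture that every quasi-Hopf algebra of prime dimension $p$ is commutative and cocommutative. He notes that it is open even in characteristic zero, and proves it for $p\le 31$. Semisimple categories of dimension $p$ and $p^2$ are classified in [ENO].

### New results

**Theorem A.** *Every Hopf algebra of dimension $p^3$ over $k$ is semisimple, is pointed, or has pointed dual.*

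Thus the list in [G] is complete. For odd $p$, the only examples that are neither semisimple nor pointed are the duals of the small quantum groups $u_q(\mathfrak{sl}_2)$ and of the Radford algebras $r(q)$.

**Theorem B.** *Let $\mathcal C$ be a finite tensor category over $k$.*

1. *If $\dim\mathcal C=p$, then $\mathcal C\simeq \mathrm{Vec}^\omega_{\mathbb Z/p}$ for some 3-cocycle $\omega$. In particular, every quasi-Hopf algebra of dimension $p$ is commutative and cocommutative.*
2. *If $\dim\mathcal C=p^2$, then $\mathcal C$ is semisimple or is the representation category of a Taft algebra.*

Theorem A is deduced from the following result.

**Theorem C.** *Let $\mathcal C$ be a nonsemisimple integral finite tensor category of dimension $p^3$ with a nontrivial invertible object. If $\mathcal C$ is not pointed, then it has a faithful $\mathbb Z/p$-grading whose trivial component is pointed. Each other component has a single simple object, which is projective of dimension $p$.*

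We do not treat positive characteristic, or general tensor categories of dimension $p^3$ without nontrivial invertible objects.

### Method and credits

Schweigert and Woike [SW] interpret the nonsemisimple Verlinde formula as follows. The tensor product acts on the Hochschild homology of the ideal of projective objects, and exchanging the two circles of the torus turns this action into a much simpler one. Their theorem requires a modular category. We apply the same idea at the level of traces, where no braiding or pivotal structure is needed. The exchange replaces the action of an arbitrary object by the action of the regular object, which is a multiple of a projection (Theorem 3.1).

Symmetries of iterated traces are studied in general in [BN, CP]. For Hopf algebras, the resulting divisibility of traces is [ZLY, Lemma 2.1], and that paper also turns it into a congruence using Newton's identities.

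Three further ingredients adapt known ideas. The 2-adic argument in Section 4 uses the rotation operators behind Frobenius–Schur indicators [NS]. Section 5 adapts the argument of Lorenz [L] and Etingof–Ostrik [EO] for the degeneracy of the Cartan matrix. Lemma 6.1 is modelled on the theorem of Hanaki and Uno on association schemes of prime order [HU].

## 2. Preliminaries

Let $\mathcal C$ be a finite tensor category. Write $\mathrm{Gr}(\mathcal C)$ for its Grothendieck ring, $P(L)$ for the projective cover of a simple object $L$, and $\varphi=(-)^{**}$. Thus
$$\dim\mathcal C=\sum_L\dim L\cdot\dim P(L).$$
We suppress associators and use the following standard facts from [EO] and [EGNO, Chapters 3–7].

**(F1)** The category $\mathcal C$ is integral, meaning that all objects have integer dimension, if and only if $\mathcal C\simeq\operatorname{Rep}H$ for a quasi-Hopf algebra $H$. Dimensions are then vector space dimensions. The regular module $R=\bigoplus_L P(L)^{\oplus\dim L}$ satisfies
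$$V\otimes R\cong R\otimes V\cong R^{\oplus\dim V},\qquad [R]=\sum_L\dim P(L)\,[L].$$

**(F2)** For a ring homomorphism $\chi:\mathrm{Gr}(\mathcal C)\to\mathbb C$ and an object $V$, the number $\chi(V)$ is an algebraic integer with $|\chi(V)|\le\dim V$.

**(F3)** Projective objects are injective and form a tensor ideal. The category is semisimple if and only if $\mathbf 1$ is projective. Also $\operatorname{Ext}^1(\mathbf 1,\mathbf 1)=0$.

**(F4)** There is an invertible object $D$ with $\varphi^2\cong D\otimes-\otimes D^{-1}$ as tensor functors. The socle of $P(L)$ is obtained from $\varphi^{-1}(L)$ by tensoring with an invertible object.

**(F5)** The dimension of a tensor subcategory divides $\dim\mathcal C$. A fully faithful tensor functor between categories of equal dimension is an equivalence. If $\mathcal C$ is faithfully $G$-graded with trivial component $\mathcal C_0$, then $\dim\mathcal C=|G|\dim\mathcal C_0$, and $\mathcal C$ is semisimple if and only if $\mathcal C_0$ is.

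**(F6)** Let $B$ be a separable algebra in $\mathcal C$ with $\operatorname{Hom}(\mathbf 1,B)=k$. Then the $B$-bimodules form a finite tensor category of dimension $\dim\mathcal C$.

**(F7)** The quantum trace of a morphism $V\to\varphi V$ is additive on compatible short exact sequences.

**Lemma 2.1.** *Let $\chi:\mathrm{Gr}(\mathcal C)\to\mathbb C$ be a ring homomorphism. Suppose that $\sum_L\chi(L)\chi(P(L))$ or $\sum_L\chi(L^*)\chi(P(L))$ equals $\dim\mathcal C$. Then $\zeta(L)=\chi(L)/\dim L$ defines a faithful grading of $\mathcal C$ by a finite group of roots of unity.*

*In particular, if $\dim\mathcal C\in\mathbb Z$ and $\mathcal C$ is not integral, then $\mathcal C$ has a nontrivial faithful grading.*

*Proof.* By (F2), $|\chi(V)|=\dim V$ for all simple and all indecomposable projective $V$. Equality in the triangle inequality shows that $\zeta$ is constant on the composition factors of each $P(L)$, hence on each block. It also shows that $\zeta$ equals $\zeta(L)\zeta(L')$ on the composition factors of $L\otimes L'$. This gives the grading.

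For the last claim, compose $\dim$ with an automorphism of $\overline{\mathbb Q}$ that moves some $\dim L$. ∎

## 3. Reciprocity

Let $\mathcal C=\operatorname{Rep}H$ be integral of dimension $n$. Consider the twisted zeroth Hochschild homology spaces
$$T=\int^{M\in\mathcal C}\operatorname{Hom}(R\otimes M,M),\qquad T'(V)=\int^{P\in\operatorname{Proj}\mathcal C}\operatorname{Hom}(P,P\otimes V).$$
Objects act on $T$ from the right and on $T'(V)$ from the left:
$$[u]\cdot V=[u\otimes 1_V],\qquad W\cdot[x]=[1_W\otimes x].$$
These operations respect the coend relations. They depend only on the isomorphism class of the acting object, and are compatible with direct sums and tensor products.

**Theorem 3.1.** *The space $T$ is a faithful $n$-dimensional module over $\mathrm{Gr}(\mathcal C)\otimes k$. For every object $V$,*
$$\operatorname{Tr}(V\mid T)=\operatorname{Tr}(R\mid T'(V))\in n\mathbb Z_{\ge0}.$$

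The two traces correspond to the two ways of cutting a torus with one circle labelled by $R$ and the other by $V$.

*Proof.* Rigidity gives an isomorphism, natural in $M$ and $M'$,
$$\operatorname{Hom}(R\otimes M,M')\cong\operatorname{Hom}(R,M'\otimes M^*)\cong\operatorname{Hom}_k(M,M'),\qquad u\mapsto\hat u.$$
Hence $T\cong\int^M\operatorname{End}_k(M)=H^*$. Under this identification $[u]$ is the functional $h\mapsto\operatorname{Tr}_M(h\hat u)$.

Let $V'\subset V$. By naturality, $\widehat{u\otimes1_V}$ preserves $M\otimes V'$, and induces the corresponding maps on $M\otimes V'$ and on $M\otimes(V/V')$. So the action on $T$ factors through $\mathrm{Gr}(\mathcal C)$.

Let $\epsilon:R\otimes\mathbf 1\to\mathbf 1$ be the counit. For simple $L$ the morphism $\epsilon\otimes1_L$ is nonzero, so $[\epsilon]\cdot L$ is a nonzero matrix coefficient of $L$. Such coefficients for distinct simple modules are linearly independent. Hence the action is faithful.

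To compare the traces, put $X=\operatorname{Hom}(R,R\otimes V)$, identified with the vector space $R\otimes V$. Since $R$ is a projective generator, $T'(V)=X/X_0$, where $X_0$ is spanned by the elements $xa-(a\otimes1_V)x$ with $a\in\operatorname{End}(R)$.

By Yoneda's lemma, each $m\in M$ determines a morphism $\iota_m:R\to R\otimes M$ such that $(u\iota_m)(1)=\hat u(m)$ for all $u$. It is linear in $m$, and $(1\otimes g)\iota_m=\iota_{g(m)}$ for every morphism $g$.

Choose dual bases $h_i$ of $H$ and $h^i$ of $H^*$. Define $\pi_i:R\otimes R\to R$ by $\hat\pi_i(h)=h^i(h)1$. Then $[\pi_i]=h^i$ in $T$. Also $\pi_i\iota_{h_j}=\delta_{ij}1_R$, so $\sum_i\iota_{h_i}\pi_i=1$ by counting dimensions. The coend relation now gives $R\cdot[x]=[\Phi(x)]$, where
$$\Phi(x)=\sum_i(\pi_i\otimes1_V)(1_R\otimes x)\,\iota_{h_i}=\sum_i\widehat{\pi_i\otimes1_V}\,(h_ix).$$

We check that $\Phi(X_0)=0$. For $a\in\operatorname{End}(R)$ write $a(h_j)=\sum_ia_{ij}h_i$. Then
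$$(1\otimes a)\iota_{h_j}=\sum_ia_{ij}\iota_{h_i},\qquad \pi_i(1\otimes a)=\sum_ja_{ij}\pi_j.$$
So $\Phi(xa)$ and $\Phi((a\otimes1)x)$ both equal $\sum_{i,j}a_{ij}(\pi_j\otimes1)(1\otimes x)\iota_{h_i}$.

It follows that
$$\operatorname{Tr}(R\mid T'(V))=\operatorname{Tr}_X\Phi=\sum_i(h^i\cdot V)(h_i)=\operatorname{Tr}(V\mid T).$$
Finally, $R\otimes R\cong R^{\oplus n}$, so $R$ acts on $T'(V)$ as $n$ times a projection. ∎

**Lemma 3.2.** *Let $\Lambda$ be a ring, free of finite rank over $\mathbb Z$, with a homomorphism $\dim:\Lambda\to\mathbb Z$. Let $q$ be a power of $p$. Suppose that $\Lambda$ has a faithful $q$-dimensional representation over $k$ with all traces in $q\mathbb Z$. Then $(x-\dim x)^q\in p\Lambda$ for all $x\in\Lambda$.*

*Proof.* Let $F(t)=\sum_jc_jt^{q-j}$ be the characteristic polynomial of $x$ in this representation. The $c_j$ are algebraic integers. Newton's identities
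$$jc_j=-\sum_{i=1}^jc_{j-i}\operatorname{Tr}(x^i)$$
show that they are rational, hence integers, and then that $q\mid jc_j$. So $p\mid c_j$ for $0<j<q$.

Faithfulness gives $F(x)=0$, hence $F(\dim x)=0$. Therefore $F(t)\equiv(t-\dim x)^q\pmod p$. ∎

**Corollary 3.3.** *If $\mathcal C$ is integral of $p$-power dimension, then $x-\dim x$ is nilpotent in $\mathrm{Gr}(\mathcal C)/p$ for every $x$. In particular, $x$ is a unit in this ring whenever $p\nmid\dim x$.*

## 4. The order of the double dual

For $g:V\to\varphi V$ put $g^{(m)}=\varphi^{m-1}(g)\cdots\varphi(g)\,g$.

**Lemma 4.1.** *Let $\eta:\mathrm{id}\to\varphi^m$ be an isomorphism of tensor functors, and suppose $V\cong\varphi V$. Then there is an isomorphism $g:V\to\varphi V$ with $g^{(m)}=\eta_V$.*

*Proof.* Since $\eta$ is monoidal, $\varphi(\eta_V)=\eta_{\varphi V}$. Take any isomorphism $g$ and put $u=\eta_V^{-1}g^{(m)}$. Naturality of $\eta$ gives $\varphi(u)g=gu$. Choose a polynomial $v$ in $u$ with $v^m=u^{-1}$. Then $(gv)^{(m)}=g^{(m)}v^m=\eta_V$. ∎

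**Proposition 4.2.** *If $\mathcal C=\operatorname{Rep}H$ is integral of odd dimension $n$, then $\varphi^n\cong\mathrm{id}$ as tensor functors.*

*Proof.* By (F5), $D^{\otimes n}\cong\mathbf 1$. So (F4) gives a monoidal isomorphism $\delta:\mathrm{id}\to\psi^2$, where $\psi=\varphi^n$. Since $\psi(\delta_V)=\delta_{\psi V}$, this defines an action of $\mathbb Z/2$ on $\mathcal C$.

Let $\mathcal E$ be the equivariantization. It is a finite tensor category of dimension $2n$, whose objects are pairs $(V,\gamma:V\to\psi V)$ with $\psi(\gamma)\gamma=\delta_V$. Put $s=(\mathbf 1,-1)$. For $V,W\in\mathcal E$, the involution $y\mapsto\gamma_W^{-1}\psi(y)\gamma_V$ of $\operatorname{Hom}_{\mathcal C}(V,W)$ has trace
$$\langle V,W\rangle:=\dim\operatorname{Hom}_{\mathcal E}(V,W)-\dim\operatorname{Hom}_{\mathcal E}(V,s\otimes W).$$
By Lemma 4.1, choose $g:R\to\varphi R$ with $g^{(2n)}=\delta_R$. We regard $R$ as a projective object of $\mathcal E$ via $\gamma=g^{(n)}$.

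*Step 1: $\langle R^{\otimes2^j},\mathbf 1\rangle$ converges to $1/n$ in the 2-adic integers $\mathbb Z_2$.*

Let $m=2^j$. The space $Y=\operatorname{Hom}_{\mathcal C}(R^{\otimes m},\mathbf 1)$ has dimension $n^{m-1}$. Rigidity gives natural isomorphisms
$$\operatorname{Hom}(U\otimes V,\mathbf 1)\cong\operatorname{Hom}(U,V^*)\cong\operatorname{Hom}(\varphi V\otimes U,\mathbf 1).$$
Define $\rho:Y\to Y$ by moving the last factor to the front in this way and precomposing with $g\otimes1$.

Moving factors one at a time is the same as moving their tensor product, and for $U=\mathbf 1$ the displayed isomorphism is $y\mapsto\varphi(y)$. Hence $\rho^m(y)=\varphi(y)g^{\otimes m}$. So $\rho^{mn}$ is the involution above. Let $Y^-$ be its $(-1)$-eigenspace.

The quasi-Hopf algebra $H$ and the map $g$ are defined over a finitely generated subfield of $k$. The algebraic numbers in this subfield form a number field $F$, independent of $j$. The characteristic polynomial of $\rho|_{Y^-}$ has coefficients in $F$.

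Each root $\xi$ of this polynomial satisfies $\xi^{2^jn}=-1$, so its order is divisible by $2^{j+1}$. Thus $2^j$ divides $[F(\xi):F]\,[F:\mathbb Q]$. Summing over the irreducible factors gives
$$2^j\mid[F:\mathbb Q]\cdot\dim Y^-.$$
Since $n^{2^j}\to1$ in $\mathbb Z_2$, the trace $n^{m-1}-2\dim Y^-$ converges to $1/n$.

*Step 2: construction of a character.*

Let $\Gamma$ and $K$ be the quotients of $\mathrm{Gr}(\mathcal E)$ and of $K_0(\operatorname{Proj}\mathcal E)$ by their ideals $\{x:sx=x\}$. Let $I$ contain one object from each pair $\{L,s\otimes L\}$ of distinct simple objects of $\mathcal E$, with $\mathbf 1\in I$.

Then $\Gamma$ has basis $I$, and $K$ has the dual basis $\{P(L)\}_{L\in I}$ with respect to $\langle\ ,\ \rangle$. The group $K$ is a $\Gamma$-bimodule and a possibly nonunital ring. Its product is given by the natural map $K\to\Gamma$ and the module structure.

Let $x=[R]\in K$. For $V\in\mathcal E$ and $L\in I$,
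$$\langle V\otimes R,L\rangle\equiv\dim\operatorname{Hom}_{\mathcal C}(V\otimes R,L)=\dim V\cdot\dim L\pmod2.$$
Hence $x\not\equiv0$ and $Vx\equiv(\dim V)x$ modulo $2K$. In particular $x^2\equiv x$. So $x^{2^j}$ converges in $\widehat K=K\otimes\mathbb Z_2$ to an idempotent $e$ with $e\equiv x\pmod 2$.

The direct summand $\widehat Ke$ of $\widehat K$ has one-dimensional reduction modulo 2, so $\widehat Ke=\mathbb Z_2e$. Therefore $Ve=(Ve)e=\chi(V)e$ for a ring homomorphism $\chi:\Gamma\to\mathbb Z_2$. Its $\mathbb Z_2$-linear extension takes the value 1 on the image of $e$.

By Step 1, $\langle e,\mathbf 1\rangle=1/n$. Hence $\langle e,L\rangle=\langle L^*e,\mathbf 1\rangle=\chi(L^*)/n$. Applying $\chi$ to $e=\sum_{L\in I}\langle e,L\rangle P(L)$ gives
$$\sum_{L\in I}\chi(L^*)\chi(P(L))=n.$$

*Step 3: conclusion.*

View $\chi$ as a character of $\mathrm{Gr}(\mathcal E)$. It satisfies $\chi(s)=-1$, so the same sum over all simple objects of $\mathcal E$ is $2n=\dim\mathcal E$.

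The values of $\chi$ generate a number field contained in $\mathbb Q_2$, whose only roots of unity are $\pm1$. Embed this field in $\mathbb C$. Lemma 2.1 gives a $\mathbb Z/2$-grading of $\mathcal E$ in which $s$ is odd.

For even $V,W$ we have $\operatorname{Hom}_{\mathcal E}(V,s\otimes W)=0$. So the forgetful functor $\mathcal E_0\to\mathcal C$ is fully faithful, and it is an equivalence by (F5). The maps $\gamma$ then form a monoidal isomorphism $\mathrm{id}\to\psi$. ∎

## 5. Dimensions of projective objects

**Theorem 5.1.** *In a nonsemisimple integral finite tensor category of $p$-power dimension, every projective object has dimension divisible by $p$.*

*Proof.* There is a monoidal isomorphism $\eta:\mathrm{id}\to\varphi^q$ with $q$ a power of $p$. For odd $p$ this is Proposition 4.2. For $p=2$ it follows from (F4) and (F5).

Let $J$ be the set of simple objects $L$ with $\varphi L\cong L$. For $L\in J$, choose $g_L:P(L)\to\varphi P(L)$ with $g_L^{(q)}=\eta_{P(L)}$. Let $\bar g_L:L\to\varphi L$ be the induced isomorphism. For $L,L'\in J$, define an operator $\Theta$ on $\operatorname{Hom}(P(L),P(L'))$ by
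$$\varphi(\Theta y)\,g_L=g_{L'}\,y.$$
Naturality of $\eta$ gives $\Theta^q=1$. So its trace $c'_{LL'}$ lies in $\mathbb Z[\zeta_q]$, where $\zeta_q$ is a primitive $q$-th root of unity. It is congruent to the Cartan number $c_{LL'}=[P(L'):L]$ modulo $1-\zeta_q$.

The quantum trace $\operatorname{tr}(g_{L'})$ vanishes. Otherwise $\mathbf 1$ would be a summand of $P(L')\otimes P(L')^*$, hence projective.

We compute this trace on the layers $M$ of the radical filtration of $P(L')$, using (F7). Isotypic components of types outside $J$ contribute zero. On the component $\operatorname{Hom}(P(L),M)\otimes L$ with $L\in J$, the induced map is $\Theta\otimes\bar g_L$. Hence
$$\sum_{L\in J}c'_{LL'}\operatorname{tr}(\bar g_L)=0\qquad\text{for all }L'\in J.$$
Since $\operatorname{tr}(\bar g_{\mathbf 1})\ne0$, the matrix $c'$ is singular. So the submatrix $c|_{J\times J}$ is singular modulo $p$.

Now suppose that $P$ is projective and $p\nmid\dim P$. By Corollary 3.3, $[P]$ is a unit in $\mathrm{Gr}(\mathcal C)/p$. The classes of projective objects therefore span this ring, so $c$ has an inverse $b$ modulo $p$.

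Both $c$ and $b$ are invariant under the permutation of simple objects induced by $\varphi$. Its orbits outside $J$ have size divisible by $p$. Thus, for $L,L'\in J$,
$$\delta_{LL'}\equiv\sum_{L''}c_{LL''}b_{L''L'}\equiv\sum_{L''\in J}c_{LL''}b_{L''L'}\pmod p.$$
This contradicts the singularity of $c|_{J\times J}$. ∎

## 6. A counting lemma and prime dimension

**Lemma 6.1.** *Let $\Lambda$ be a ring with $\mathbb Z$-basis $b_0=1,b_1,\dots,b_{r-1}$ and nonnegative structure constants. Let $\dim:\Lambda\to\mathbb Z$ be a homomorphism with $d_i=\dim b_i>0$. Assume:*

*(a) there is an element $N=\sum_ia_ib_i$ with positive integer coefficients such that $\dim N=p$ and $xN=Nx=(\dim x)N$ for all $x$;*

*(b) $x-\dim x$ is nilpotent in $\Lambda/p$ for all $x$.*

*Let $t$ be the trace of the left regular representation. Then $\Lambda\otimes\mathbb Q$ is semisimple, and for every $i\ne0$,*
$$a_i=1,\qquad t(b_i)=rd_i-p,\qquad d_i\ge p/r.$$

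*Proof.* Let $\bar\Lambda$ be the image of $\Lambda$ in the maximal semisimple quotient of $\Lambda\otimes\mathbb Q$. Let $\bar r\le r$ be its rank and $\bar t$ its regular trace.

The element $b_i$ has the same set of eigenvalues on $\Lambda$ and on $\bar\Lambda$. By the Perron–Frobenius theorem they have modulus at most $d_i$. On $\Lambda$, each diagonal entry of $b_i$ is at most $d_i$, and for $i\neq0$ the entry at $b_0$ is zero. So for $i\ne0$ the eigenvalues are not all equal to $d_i$, and $\bar t(b_i)<\bar rd_i$.

By (b), $\bar t(b_i)\equiv\bar rd_i\pmod p$. Hence $\bar t(b_i)=\bar rd_i-pu_i$ for $i\ne0$, with integers $u_i\ge1$.

By (a), $N/p$ acts as a projection of rank one. Therefore
$$p=\bar t(N)=\bar rp-p\sum_{i\ne0}a_iu_i.$$
So $\bar r-1=\sum_{i\ne0}a_iu_i\ge r-1$. This forces $\bar r=r$ and $a_i=u_i=1$ for $i\ne0$. The last inequality in the statement follows from $t(b_i)\ge0$. ∎

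**Proof of Theorem B(1).** If $\mathcal C$ has a nontrivial faithful grading, then its trivial component has dimension 1, so all simple objects are invertible. By Lemma 2.1, $\mathcal C$ is therefore integral in every case.

Apply Lemma 6.1 to $\mathrm{Gr}(\mathcal C)$ with $N=[R]$, using (F1) and Corollary 3.3. It gives $\dim P(L)=1$ for every simple $L\not\cong\mathbf 1$. At least one such $L$ exists, since $\operatorname{Ext}^1(\mathbf 1,\mathbf 1)=0$. These objects are invertible and projective. Hence $\mathcal C$ is pointed and semisimple. ∎

## 7. Dimensions $p^2$ and $p^3$

In this section $\mathcal C$ is integral, nonsemisimple and **not pointed**. Let $A$ be its group of invertible objects. We assume that either $\dim\mathcal C=p^2$, or $\dim\mathcal C=p^3$ and $A\ne1$.

The order of $A$ is a power of $p$, and Theorem 5.1 gives
$$\dim\mathcal C>|A|\dim P(\mathbf 1)\ge p|A|.$$
So $|A|=1$ in the first case and $|A|=p$ in the second. In both cases $\dim\mathcal C=p^2|A|$. Let $\alpha$ generate $A$.

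Call a simple object $L$ *stable* if $|A|=p$ and $\alpha\otimes L\cong L$, and *free* otherwise. A stable $L$ satisfies $(\alpha-1)[L]=0$, so $[L]$ is not a unit modulo $p$. By Corollary 3.3, $p\mid\dim L$.

Let $L_0=\mathbf 1,L_1,\dots,L_{r-1}$ represent the left $A$-orbits of simple objects. Write $d_i=\dim L_i$ and $P_i=P(L_i)$. By Theorem 5.1, $\dim P_i=pa_i$ for a positive integer $a_i$. The dimension formula becomes
$$\sum_{i\text{ free}}a_id_i+\sigma=p,\qquad\text{where }\sigma=\sum_{i\text{ stable}}a_i\frac{d_i}{p}.\tag{7.1}$$

In particular $r\le p$. So a permutation of the orbits that has $p$-power order and fixes the orbit of $\mathbf 1$ is trivial. This applies to $-\otimes\alpha$, and also to $\varphi$, as in the proof of Theorem 5.1. By symmetry, left and right orbits coincide. In particular, duals of stable objects are stable.

It follows that $\Lambda=\mathrm{Gr}(\mathcal C)/(\alpha-1)\mathrm{Gr}(\mathcal C)$ is a ring with basis $b_i=[L_i]$. By (F1), the image of $[R]$ in $\Lambda$ is $p|A|N$, where
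$$N=\sum_{i\text{ free}}a_ib_i+\sum_{i\text{ stable}}a_i\frac{b_i}{p}\in\Lambda\otimes\mathbb Q.$$
This element satisfies $\dim N=p$ and $xN=Nx=(\dim x)N$.

**Lemma 7.1.** *There is a stable simple object.*

*Proof.* Suppose not. Then Lemma 6.1 applies to $\Lambda$. Since $\mathcal C$ is not pointed, $r\ge2$. Since $d_i\ge2$ for $i\ne0$, equation (7.1) gives $r<p$. Thus $r\nmid p$, and for $i\neq0$ we obtain
$$a_i=1,\qquad d_i>\frac pr,\qquad a_0=p-\sum_{j\ne0}d_j<\frac pr.\tag{7.2}$$

Let $\ell(V)$ be the number of noninvertible composition factors of $V$. Lemma 6.1 gives
$$t(V)=r\dim V-p\,\ell(V).$$
By (7.2), $\ell(V)<r\dim V/p$ for $V\neq 0$. Hence $\ell(P_i)\le r-1$ for $i\ne0$, and $\ell(P_0)<ra_0$.

Computing $\ell(R)$ from the two descriptions of $R$ in (F1) gives $\sum_id_i\ell(P_i)=p(r-1)$. By (7.1), this says
$$\sum_id_i\bigl(\ell(P_i)-(r-1)a_i\bigr)=0.$$
The term $i=0$ is less than $a_0$. Every other term is either zero or at most $-d_i<-a_0$. So all terms vanish. Thus $t(P_i)=pa_i$ for all $i$, and hence $t(P)=\dim P$ for every projective $P$.

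For every object $V$ we now have
$$t\bigl(([P_1]-N)[V]\bigr)=p\dim V-p\dim V=0.$$
The trace form of the semisimple algebra $\Lambda\otimes\mathbb Q$ is nondegenerate, so $[P_1]=N$.

Therefore $P_1$ has an invertible composition factor, so it is not simple. It also has exactly one composition factor in the orbit of $L_1$. But its top and its socle both lie in that orbit, by (F4) and the fact that $\varphi$ preserves each orbit. This is a contradiction. ∎

**Proof of Theorem B(2).** Let $\mathcal C$ be any nonsemisimple finite tensor category of dimension $p^2$. By (F5) and Theorem B(1), it has no nontrivial faithful grading. So it is integral by Lemma 2.1.

If it were not pointed, we would have $A=1$ and no stable objects, contradicting Lemma 7.1. So it is pointed. By (F3) and Theorem 5.1 it has exactly $p$ simple objects.

By [EG, Theorem 1.1], a quasi-Hopf algebra with such a representation category is twist equivalent either to a Hopf algebra or to an exceptional algebra of dimension $p$, $p^3$ or $32$. (That theorem is stated over $\mathbb C$ and transfers to $k$ by the Lefschetz principle.) So $\mathcal C$ is the representation category of a nonsemisimple Hopf algebra of dimension $p^2$. This is a Taft algebra [N]. ∎

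We return to the standing assumptions of this section, now with $\dim\mathcal C=p^3$.

**Lemma 7.2.** *Every noninvertible simple object is stable.*

*Proof.* Let $f$ be the number of free orbits. For $x\in\Lambda\otimes\mathbb Q$ put
$$\tau(x)=\sum_{j\text{ free}}(\text{coefficient of }b_j\text{ in }b_jx).$$

If $L$ is stable, then $L\otimes V$ is invariant under $\alpha\otimes-$ for every $V$. So all $p$ members of a free orbit occur in it with the same multiplicity. Hence $p\Lambda$ and the stable $b_i$ span a right ideal of $\Lambda$.

The quotient has dimension $f$ over $\mathbb F_p$, and $x\in\Lambda$ acts on it with trace $\tau(x)\bmod p$. By Corollary 3.3,
$$\tau(x)\equiv f\dim x\pmod p.$$

Each summand of $\tau(b_i)$ is at most $d_i$, and for $i\ne0$ the summand $j=0$ vanishes. Consequently:

- $\tau(b_0)=f$;
- $\tau(b_i)\le fd_i-p$ for free $i\ne0$;
- $\tau(b_i)\le(f-1)d_i$ for stable $i$.

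Since $b_jN=d_jN$, we also have $\tau(N)=\sum_{j\text{ free}}a_jd_j=p-\sigma$. Therefore
$$p-\sigma=\tau(N)\le f(p-\sigma)-p(f-1)+(f-1)\sigma=p-\sigma.$$
Equality must hold in all the estimates. In particular, $b_jb_i=d_ib_j$ for all stable $i$ and all free $j\ne0$.

Suppose that a free $j\ne0$ exists. The objects $V$ with $b_j[V]\in\mathbb Zb_j$ are closed under direct sums, subquotients and tensor products. They include the stable simple objects, which are closed under duals. So they include the tensor subcategory generated by the stable simple objects.

By Lemma 7.1 this subcategory has dimension at least $1+p^2$, so it equals $\mathcal C$ by (F5). But $b_j[R]=d_j[R]$ involves $b_0$, a contradiction. ∎

**Lemma 7.3.** *For $i,j\ne0$ we have $b_ib_j\in p\Lambda$.*

*Proof.* The direct sums of copies of a stable simple object form a module category of rank one over the pointed fusion subcategory spanned by $A$. So the associator of that subcategory is trivial, and $B=\bigoplus_{m=0}^{p-1}\alpha^m$ is a separable algebra, the group algebra of $A$. Let $\mathcal D$ be the category of $B$-bimodules. It has dimension $p^3$ by (F6).

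We have $\dim(M\otimes_BM')=\dim M\cdot\dim M'/p$. Indeed, as functions of the right module $M$, both sides are Perron–Frobenius eigenvectors for the left action of $\mathrm{Gr}(\mathcal C)$, and they agree at $M=B$. So the dimension of $M$ in $\mathcal D$ is $\dim M/p$. This is a rational algebraic integer, so $\mathcal D$ is integral.

The category $\mathcal D$ is not semisimple. Otherwise the surjection $B\otimes P_0\otimes B\to B$ would split, making $\mathbf 1$ projective in $\mathcal C$.

*Claim: no stable simple object $L=L_i$ underlies a $B$-bimodule.*

Suppose that $U$ is such a bimodule. By separability, $U$ is a summand of $B\otimes L\otimes B$. The map
$$B\otimes P_i\otimes B\to B\otimes L\otimes B$$
is a projective cover in $\mathcal C$, because $B$ is a sum of invertible objects. Its source is projective in $\mathcal D$, so it is also a projective cover in $\mathcal D$.

The projective cover of $U$ in $\mathcal D$ is a direct summand of this map, so it is also a projective cover in $\mathcal C$. Its underlying object is therefore $P_i$, and its dimension in $\mathcal D$ is $a_i$. By (7.1), $0<a_i<p$. This contradicts Theorem 5.1 for $\mathcal D$ and proves the claim.

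The endomorphism algebra of the right module $L\otimes B$ is $\operatorname{Hom}(L,L\otimes B)$. This is a twisted group algebra of the cyclic group $A$, hence is isomorphic to $k^p$. So
$$L\otimes B=U_1\oplus\dots\oplus U_p$$
for pairwise nonisomorphic right modules $U_m$, each with underlying object $L$. The functor $\alpha\otimes-$ permutes them.

If it fixed $U_1$, the same argument would split the bimodule $B\otimes U_1$ into $p$ bimodules with underlying object $L$, contrary to the claim. So it permutes the $U_m$ transitively.

Similarly, splitting $B\otimes L_j$ gives $L_j$ a left $B$-module structure. Then
$$L_i\otimes L_j\cong(L_i\otimes B)\otimes_BL_j\cong\bigoplus_{m=0}^{p-1}\alpha^m\otimes(U_1\otimes_BL_j).$$
The class of this object lies in $p\Lambda$. ∎

**Proof of Theorem C.** Put $\beta_0=1$ and $\beta_i=b_i/p$ for $i\ne0$. Let $\Lambda^+$ be their $\mathbb Z$-span.

For $i,j\ne0$, Lemma 7.3 gives $b_ib_j=p\sum_mw_mb_m$ with nonnegative integers $w_m$. Taking dimensions, and using $p\mid d_m$ for all $m\ne0$, we get $p\mid w_0$. Hence
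$$\beta_i\beta_j=\frac{w_0}{p}+\sum_{m\ne0}w_m\beta_m\in\Lambda^+.$$
So $\Lambda^+$ is a ring with nonnegative structure constants. It contains $N=\sum_ia_i\beta_i$, so condition (a) of Lemma 6.1 holds.

To check condition (b), put $\varepsilon=\frac1p\sum_m\alpha^m$. This is a central idempotent of $\mathrm{Gr}(\mathcal C)\otimes\mathbb Q$, and $\Lambda\otimes\mathbb Q\cong\varepsilon(\mathrm{Gr}(\mathcal C)\otimes\mathbb Q)$. So $\Lambda^+$ acts faithfully on $T\varepsilon$.

For $0<m<p$, the element $\alpha^m$ acts on $T$ as a nonidentity operator of finite order. Its trace lies in $p^3\mathbb Z_{\ge0}$ by Theorem 3.1, so the trace is zero. Hence $\dim T\varepsilon=p^2$. For $i\ne0$ we have $[L_i]=[L_i]\varepsilon$, so
$$\operatorname{Tr}(\beta_i\mid T\varepsilon)=\frac1p\operatorname{Tr}(L_i\mid T)\in p^2\mathbb Z.$$
Lemma 3.2 with $q=p^2$ now gives condition (b).

By Lemma 6.1, $a_i=1$ for $i\ne0$. Thus $\dim P_i=p$, while $p\mid d_i$. So $L_i=P_i$ is projective of dimension $p$, and $\dim\beta_i=1$. The inequality $\dim\beta_i\ge p/r$ then gives $r=p$.

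Since all $\beta_i$ have dimension 1, they are closed under multiplication. They have inverses, because $\mathbf 1$ occurs in $L_i\otimes L_i^*$. So they form a group of order $p$.

Assign degree $\beta_i$ to $L_i$ for $i\ne0$, and degree $\beta_0$ to the invertible objects. Each $L_i$ with $i\ne0$ is simple, projective and injective, so it forms a block by itself. The assignment therefore defines the required grading. ∎

## 8. Proof of Theorem A

The case $p=2$ is in [S], so let $p$ be odd. We use two classical results. By Larson and Radford [LR], $H$ is semisimple if and only if $H^*$ is, if and only if $\operatorname{Tr}(S^2)\ne0$. By Radford's formula [R], $S^4=\mathrm{id}$ if neither $H$ nor $H^*$ has a nontrivial grouplike element.

Suppose that $H$ is a counterexample. Then $\operatorname{Rep}H$ and $\operatorname{Rep}H^*$ are both nonsemisimple and not pointed.

If $S^4=\mathrm{id}$, then $\operatorname{Tr}(S^2)$ is an odd integer, so $H$ is semisimple. Hence $H$ or $H^*$ has a nontrivial grouplike element. Replacing $H$ by $H^*$ if necessary, we may assume that $\operatorname{Rep}H$ has a nontrivial invertible object.

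Theorem C gives a faithful $\mathbb Z/p$-grading of $\operatorname{Rep}H$. It corresponds to a central grouplike element $z\in H$ of order $p$. The trivial component is $\operatorname{Rep}K$, where $K=H/(z-1)H$ is nonsemisimple of dimension $p^2$. By Theorem C this component contains every one-dimensional $H$-module. So every grouplike element of $H^*$ lies in $K^*$.

The element $z$ defines a nontrivial one-dimensional $H^*$-module. So Theorem C also applies to $\operatorname{Rep}H^*$, and gives a central grouplike element of order $p$ in $H^*$.

This element lies in $K^*$ and is central there. It therefore defines a faithful $\mathbb Z/p$-grading of $\operatorname{Rep}K^*$ whose trivial component has dimension $p$. By Theorem B(1) and (F5), $K^*$ is semisimple. Hence $K$ is semisimple, a contradiction. ∎
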